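\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\renewcommand\theenumi{\alph{enumi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\qu}{/\!\!/}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\ovl}{\overline}
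\newcommand{\Mr}{\ovl{\mathcal M}{}^{\,r}_{0,m}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Convergence of the quantum Kirwan morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $G$ act on a smooth polarized projective variety $X$, with no strictly semistable points. Woodward's quantum Kirwan morphism $QH_G(X)\to QH(X\qu G)$ is defined as a formal power series. We prove, with no further hypothesis, that it converges to a holomorphic map whose derivative intertwines convergent quantum products. The main geometric input is an exponential bound for the genus zero Gromov-Witten invariants of projective orbifolds.
\end{abstract}

\maketitle
\tableofcontents

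\section{Introduction}

In this paper we show that the quantum Kirwan morphism of Woodward \cite{W1,W3} is analytic. This morphism deforms Kirwan's map by counting affine gauged maps, and it plays the role of the mirror map for an arbitrary geometric invariant theory quotient. It is constructed as a formal series in the bulk and Novikov variables, as are the two quantum products that it intertwines. We prove that all three series converge. The group may be non-abelian, the quotient may be an orbifold, and nothing is assumed about positivity, semisimplicity or the quantum cohomology of $X$.

Let $G$ be a connected complex reductive group acting on a smooth projective variety $X$ with an ample $G$-line bundle $L$. Suppose that every semistable point is stable, and put $Y=X\qu G=[X^{\rm ss}/G]$. Cohomology has complex coefficients, and $I_Y$ denotes the inertia stack. The {\em energy} of $d\in H_2^G(X,\Q)$ is $E(d)=(c_1^G(L),d)$. By \cite[Theorem 1.3]{W1} the formal map
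\begin{gather*}
\kappa_X^G(\alpha)=\sum_d q^d\kappa_d(\alpha),\\
\kappa_d(\alpha)=\sum_{n\ge0}\frac1{n!}\ev_{\infty,*}\Big(\ev^*(\alpha,\dots,\alpha)\cap[\ovl{\cM}{}^G_{n,1}(\mathbb A,X,d)]^{\rm vir}\Big)\in H(I_Y)
\end{gather*}
satisfies
\begin{equation}\label{star}
D_\alpha\kappa_X^G(a\star_\alpha b)=D_\alpha\kappa_X^G(a)\star_{\kappa_X^G(\alpha)}D_\alpha\kappa_X^G(b).
\end{equation}
As in \cite{W1}, the class $\alpha$ is even, and the class inserted from the moduli space of scaled curves is $1$.

Since $H_G(X)$ is infinite-dimensional we need a norm on it. Let $T\subset G$ be a maximal torus, so that $H_G(X)\subset H_T(X)$. Choose a homogeneous basis $e_a$ of $H_T(X)$ over $H(BT)=\C[\lambda]$. The norm of $\sum c_{a,\mu}\lambda^\mu e_a$ is $\sum|c_{a,\mu}|$, and $\C[\lambda]$ is normed in the same way. Let $\cB$ be the completion of $H_G^{\rm even}(X)$.

\begin{theorem}[Convergence of the quantum Kirwan morphism]\label{main}
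Let $X$ be a smooth polarized projective $G$-variety such that every semistable point is stable.
\begin{enumerate}
\item {\rm (Exponential bound)} Each $\kappa_d$ is an entire function on $\cB$. For every $R>0$ there is a constant $C$ such that
\[
\|\kappa_d(\alpha)\|\le C^{1+E(d)}\qquad\text{for all $d$ and all $\|\alpha\|\le R$.}
\]
If $q^d=e^{-\rho E(d)}$ with $\rho$ sufficiently large in terms of $R$, then $\kappa_X^G$ converges uniformly on this ball.
\item {\rm (Analytic $\star$-morphism)} There are balls $U\subset\cB$ and $U'\subset H^{\rm even}(I_Y)$ around the origin with the following property. For $q^d=e^{-\rho E(d)}$ and all large $\rho$, the two quantum products converge on $U$ and $U'$, the holomorphic map $\kappa_X^G$ sends $U$ into $U'$, and \eqref{star} holds on $U$.
\end{enumerate}
\end{theorem}

The following example shows that the form of the bound cannot be improved.

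\begin{example}[A point as a quotient]
Let $G=\C^\times$ act in the standard way on $X=\PP^1$, with quotient a point. Let $\xi_\pm\in H^2_G(X)$ be the classes of the fixed points, and take $\alpha=t\xi_+^2/2$. We discard the classes with $(\xi_-,d)>0$ and index the others by $j=(\xi_+,d)$. By Theorem \ref{adiabatic} and Proposition \ref{clutch} below, the rotation-equivariant extension of $\kappa_X^G$ is
\[
\hat\kappa=\hbar\log\sum_{j\ge0}\frac{q^je^{tj^2\hbar/2}}{j!\,\hbar^j}
=\sum_{j\ge1}\frac{q^je^{tj\hbar/2}}{j!\,\hbar^{j-1}}\sum_{\Upsilon}(e^{t\hbar}-1)^{\#\mathrm{Edge}(\Upsilon)},
\]
where $\Upsilon$ runs over the connected simple graphs on $j$ labelled vertices. At $\hbar=0$ only trees contribute, so $\kappa_j(\alpha)=j^{j-2}t^{j-1}/j!$. The radius of convergence in $q$ is $1/(e|t|)$. Thus exponential growth occurs, and the constant in Theorem \ref{main} must depend on $R$. For $t\hbar>0$ the graphs containing one fixed spanning tree already give superexponential growth, so the theorem is false for $\hat\kappa$.
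\end{example}

The proof of Theorem \ref{main} begins with the source and the target of the morphism. We write $|\beta|$ for the degree of a curve class with respect to a fixed very ample class on the coarse moduli space.

\begin{theorem}[Growth of Gromov-Witten invariants]\label{growth}
There is a constant $C$, depending only on the target and the chosen norms, such that
\[
\|\langle\gamma_1,\dots,\gamma_n\rangle_{0,n,\beta}\|\le n!\,C^{n+|\beta|}\prod_i\|\gamma_i\|
\]
in each of the following cases.
\begin{enumerate}
\item {\rm (Orbifolds)} The target is a smooth proper Deligne-Mumford quotient stack $Y$ with projective coarse moduli space, and $\gamma_i\in H(I_Y)$.
\item {\rm (Equivariant invariants)} The target is a smooth projective variety $X$ with an action of a torus $T$, and $\gamma_i\in H_T(X)$.
\end{enumerate}
\end{theorem}

The earlier results closest to Theorem \ref{main} concern toric targets. Iritani \cite{I1} treated toric varieties and the quantum Lefschetz principle, and Coates-Corti-Iritani-Tseng \cite{CCIT} proved that the mirror map of a toric stack is analytic. Convergence of the genus zero potential of a variety was conjectured by Kontsevich-Manin \cite{KM}. Bounds or convergence were obtained for complete intersections by Zinger \cite{Zin}, for flag varieties by Li-Liu-Yu-Zhang \cite{LLYZ}, and for GKM manifolds by Milanov \cite{Mil} and Iritani \cite{I5}. McLean \cite{McL} bounded the genus zero invariants of every smooth projective variety, though not strongly enough to give convergence. The idea of estimating virtual classes through Segre classes and positivity appears in his paper.

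To prove Theorem \ref{growth} we stabilize the domain curves by marking hyperplane sections, as in Fulton-Pandharipande \cite{FP}. We then represent obstruction classes by simple poles at $O(n+|\beta|)$ further points. This places the obstruction cone in a sum of line bundles with nef duals, where a B\'ezout inequality bounds its degree. No convex ambient space is used, and this is what allows orbifold targets. The argument occupies Sections \ref{size}--\ref{gw}.

In Section \ref{gauged} we deduce Theorem \ref{main} using Woodward's localized adiabatic limit theorem. The localized gauged potential diverges in general, but we show that its coefficient of $q^d$ is exponentially bounded on a circle $|\hbar|\asymp 1/(1+E(d))$. That such estimates can control a mirror map is an idea of Iritani \cite{I1}. We use them to show that a residue equation for $\kappa_X^G$, of the kind introduced by Dijkgraaf-Witten \cite{DW}, is analytic.

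\section{Cycles in seminegative bundles}\label{size}

In Sections \ref{size}--\ref{gw} there is an integer parameter $m\ge3$. {\em Bounded} means bounded in terms of the target and of auxiliary choices made once for that target. The letter $C$ denotes a bounded constant, which may change from line to line. Proper stacks are Deligne-Mumford with projective coarse spaces, and intersection theory has rational coefficients \cite{Ful,Vis}. A line bundle and its first Chern class are denoted by the same letter.

\subsection{The size of a cycle}

\begin{definition}
Let $B$ be a proper stack equipped with a finite {\em list} of nef line bundles $\ell_j$.
\begin{enumerate}
\item (Seminegative bundles) A vector bundle $W$ on $B$ is {\em seminegative} if $W^\vee$ is nef. Then $\xi=\cO(1)$ is nef on the bundle of lines $\PP(W\oplus\cO)$, and it is trivialized on the open subset $W$. We call $W$ {\em elementary} if it is a sum of $O(m)$ line bundles, each inverse to a product of boundedly many members of the list. The empty product is allowed.
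\item (Size) The {\em size} of an integral locally closed substack $S\subset W$, with closure $\ovl S\subset\PP(W\oplus\cO)$, is
\[
\sigma(S)=\int_{\ovl S}(1-\xi)^{-1}\prod_j(1-\ell_j)^{-1}.
\]
This is a sum of non-negative intersection numbers. We extend $\sigma$ additively to effective cycles, and we identify a reduced substack with the sum of its components.
\item (Order) Let $W'$ be seminegative on a proper stack $B'$ over $B$, equipped with the pulled back list. A rational map $\Phi:S\dashrightarrow W'$ over $B$ has {\em order at most} $c$, where $c\ge1$, if it extends to a section of $W'\otimes\cO(c)$ on some proper birational modification of $\ovl S$ that maps to $B'$.
\end{enumerate}
\end{definition}

For example, a fiberwise polynomial map of degree at most $c$, with coefficients regular on $B$, has order at most $c$.

\begin{lemma}[B\'ezout inequalities]\label{bezout}
Let $S\subset W$ be as above, of dimension $s$.
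\begin{enumerate}
\item {\rm (New variables)} If $W'$ is a sum of $M$ line bundles on $B$, each inverse to a product of at most $c\ge1$ members of the list, then $\sigma(S\times_BW')\le 2^{M+s}c^s\sigma(S)$. For any nef line bundles $\ell'_i$, the size of $S\times_B\bigoplus_i(\ell_i')^{-1}$ equals the size of $S$ for the list enlarged by the $\ell'_i$.
\item {\rm (Images)} If $\Phi$ has order at most $c$, then the closure of its image has size at most $c^s\sigma(S)$.
\item {\rm (Equations)} If moreover $B'=B$ and $\Phi$ is a morphism, then the cycle of the normal cone of $\Phi^{-1}(0)$ in $S$, viewed in $W\oplus W'$, has size at most $c^s\sigma(S)$. So does $\Phi^{-1}(0)_{\rm red}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The closure of $S\times_BW'$ is the birational image of the bundle $\PP(\cO(-1)\oplus W')$ over $\ovl S$. Its size is therefore obtained by inserting $c(W')^{-1}$ in the integral defining $\sigma(S)$. This gives the second claim. In the first, the coefficients of $c(W')^{-1}$ in degrees at most $s$, as a series in the $\ell_j$, have sum at most $c^s\binom{M+s}{s}$.

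(b) Pass to a modification of $\ovl S$ that maps to $\PP(W'\oplus\cO)$, and let $\xi'$ be the hyperplane class there. The map $(\Phi,1):\cO(-c)\to W'\oplus\cO$ factors through the tautological line, so $c\xi-\xi'$ is effective. Let $e$ be the dimension of the general fiber of $\Phi$. This fiber is an algebraic space, quasi-finite over a fiber of $W$, so $\xi^e$ has degree at least one on its closure. For a monomial $\ell^\mu$ of the appropriate degree, nefness gives
\[
\int_{\ovl{\Phi(S)}}(\xi')^i\ell^\mu\le\int(\xi')^i\xi^e\ell^\mu\le c^i\int_{\ovl S}\xi^{i+e}\ell^\mu .
\]
Now sum over the monomials.

(c) By (b) the graph of $\Phi$ has size at most $c^s\sigma(S)$. As $t\to\infty$ the closures of the graphs of $t\Phi$ tend to an effective cycle of the same size. This cycle contains the cycle of the normal cone, by MacPherson's graph construction \cite[Remark 5.1.1]{Ful}. The cone projects onto the zero locus, and the projection has order one.
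\end{proof}

Thus, when $s=O(m)$, each of the following operations multiplies the size by at most $C^m$: adjoining variables in an elementary bundle, and taking the image, zero locus or normal cone for a map of bounded order. The bundle in which the equations take values need only be seminegative.

\subsection{Integrals of differential forms}

\begin{lemma}\label{forms}
Let $M$ be a fixed smooth proper stack and $h$ the pull-back of an ample class on its coarse space. Let $\ev_1,\dots,\ev_n:B\to M$ be morphisms, and let $A$ be a limit of classes of effective cycles on $B$. Then for $\gamma_i\in H(M)$,
\[
\Big|\int_A\prod_i\ev_i^*\gamma_i\Big|\le C^n\prod_i\|\gamma_i\|\int_A\prod_i(1-\ev_i^*h)^{-1}.
\]
\end{lemma}

\begin{proof}
Represent $h$ by an orbifold K\"ahler form $\varpi$, and a basis of $H(M)$ by smooth forms. In a product unitary coframe on $M^n$, the exterior product of the $\gamma_i$ is a sum of terms $\varphi_I\wedge\ovl\varphi_J$. The absolute values of the coefficients have sum at most $C^n\prod\|\gamma_i\|$. On a complex $k$-plane, a term of degree $2k$ vanishes unless $|I|=|J|=k$. In that case it is bounded by $2^k$ times the volume form $(\sum_i\varpi_i)^k/k!$, and $k\le n\dim M$. Integrate this inequality over an effective cycle and pass to the limit.
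\end{proof}

The lemma applies to push-forwards of products of nef classes. In particular it applies to each component of the Segre class $s(\cD)$ of a cone $\cD$ in a seminegative bundle, since $s(\cD)$ is the push-forward of $(1-\xi)^{-1}\cap[\ovl\cD]$.

\section{Sections on twisted curves}\label{curves}

Fix bounded integers $r$ and $J$. Let $\Mr$ be the stack of balanced twisted curves with stable coarse curve of genus zero and stabilizer $\mu_r$ at every node and at each of the markings $z_1,\dots,z_m$. It is smooth and proper, and it is a root stack over $\ovl M_{0,m}$ \cite{Ols}. Let $\omega$ be the logarithmic dualizing sheaf of the universal curve. It is pulled back from the coarse curve, where it is fiberwise ample and globally generated. Its degree on a component with $s$ special points is $s-2$.

\subsection{Test points}

A vector of residues at the markings, with sum zero, defines a section of $\omega$ over the whole universal curve. Choose $J$ such sections $\eta_j$, with zero divisors $D_j$.

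\begin{lemma}[Test points]\label{test}
For general $\eta_1,\dots,\eta_J$ the following hold.
\begin{enumerate}
\item Each $D_j$ is finite and flat over $\Mr$ and avoids the special points.
\item The open set $\mathcal U\subset\Mr$ over which $D_1+\dots+D_J$ has reduced fibers contains any finite set of points prescribed in advance.
\item For $k\le J$, the divisor $D_1+\dots+D_k$ has more than $(k-1)(s-2)$ distinct points on every component with $s$ special points of every curve.
\end{enumerate}
\end{lemma}

\begin{proof}
The residue at a special point is a proper partial sum of the residues at the markings, so it is non-zero in general. This gives (a), and (b) follows from Bertini's theorem.

A component with $s$ special points determines a partition of the markings into $s$ sets and a point of $M_{0,s}$. Fix both. As the residues vary, the restrictions of $\eta_1,\dots,\eta_k$ run over all $k$-tuples of sections of a line bundle of degree $s-2$ on $\PP^1$. The tuples of non-zero sections with at most $(k-1)(s-2)$ distinct zeros have codimension at least $s-2$. There are finitely many partitions and $\dim M_{0,s}=s-3$, so (c) follows.
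\end{proof}

An $r$-torsion line bundle on a curve in $\Mr$ is determined by its characters at the markings. These are arbitrary elements of $\Z/r$ with sum zero. Choose a proper integral stack $B\to\Mr$, whose part $B^\circ$ over $\mathcal U$ is \'etale of some degree $\Delta$, such that over $B$:
\begin{itemize}
\item each $D_j$ is a sum of sections, called {\em test points}, and each marking gerbe has a section;
\item all these torsion bundles $\cN$ are defined on the universal curve $\pi:\cC\to B$, with $\cN^r\cong\cO$, and are trivialized along all these sections.
\end{itemize}
One can take a component of the normalized moduli stack of such data. Let $\Pi$ be the set of test points and markings. For $x\in\Pi$ put $\omega_x=x^*\omega$. This line bundle is globally generated. It is trivial if $x$ is a marking, and it is the cotangent line if $x$ is a test point. We give $B$ the list $(\omega_x)_{x\in\Pi}$.

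\begin{lemma}[Size of the base]\label{base}
$\sigma(B)\le C^m m!\,\Delta$.
\end{lemma}

\begin{proof}
For $i\ge1$ we have $\sum_x\omega_x^i=J\varkappa_i$, where $\varkappa_i=\pi_*(\omega^{i+1})$. Let $\bar\psi_j$ be the pull-back of $\psi_j$ from $\ovl M_{0,j}$. The comparison formula for forgetting a marking \cite{AC} gives $\varkappa_i=\sum_{j=4}^m\bar\psi_j^i$. Hence
\[
\sigma(B)=\Delta\int_{\ovl M_{0,m}}\exp\Big(J\sum_{i\ge1}\varkappa_i/i\Big)=\Delta\int_{\ovl M_{0,m}}\prod_{j=4}^m(1-\bar\psi_j)^{-J}.
\]
The classes $\bar\psi_j$ and $\psi_j$ are nef and $\psi_j-\bar\psi_j$ is effective. So each monomial $\prod\bar\psi_j^{a_j}$ has integral at most $\int\prod\psi_j^{a_j}=(m-3)!/\prod a_j!$. There are at most $2^{(J+1)m}$ monomials of degree $m-3$, counted with multiplicity.
\end{proof}

\subsection{Spaces of sections}

Let $\mathcal T\subset\bigoplus_{x\in\Pi}\omega_x^{-1}$ be the open set of tuples $(t_x)$ over $B^\circ$ with all $t_x\ne0$. By Lemmas \ref{bezout} and \ref{base},
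\begin{equation}\label{sizeT}
\sigma(\mathcal T)\le C^mm!\,\Delta .
\end{equation}
Let $\cL=\cN\otimes\omega^e$ with $2\le e<J$. By Serre duality $\cL$ has no $H^1$ on the fibers. Over $\mathcal T$, a section $y$ of $\cL$ on a fiber has numerical {\em values}
\[
y[x]=y(x)\,t_x^e\in\C,\qquad x\in\Pi .
\]
They determine $y$, because $e<J$. So they embed $\pi_*\cL$ as a subbundle of a trivial bundle on $\mathcal T$.

\begin{proposition}[Adjoining a section]\label{adjoin}
Let $S$ be an integral substack, of dimension $O(m)$, of a seminegative bundle $\bigoplus_x\omega_x^{-1}\oplus W$, and suppose that $S$ lies over $\mathcal T$. Embed $S\times_B\pi_*\cL$ by using the values $y[x]$ as additional coordinates. Then $\sigma(S\times_B\pi_*\cL)\le C^m\sigma(S)$.
\end{proposition}

\begin{proof}
Put $D=D_1+\dots+D_e$, so that $\cL=\cN(D)$. On $B$ there is an exact sequence of vector bundles
\[
0\to\pi_*\cN\to\pi_*\cL\to\pi_*(\cN(D)/\cN)\to R^1\pi_*\cN\to0 .
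\]
The first term is zero unless $\cN$ is trivial, in which case the residue at $z_1$ splits it off. So $\pi_*\cL=\pi_*\cN\oplus V$, where $V$ is the kernel of the last map.

The bundle $R^1\pi_*\cN$ is seminegative. Indeed its dual is a summand of the Hodge bundle of the cyclic cover defined by $\cN$, whose coarse space is a family of nodal curves. The Hodge bundle is nef by Fujita \cite{Fuj}. (Over a curve in the boundary it is, after a finite base change, an extension of a trivial bundle by the Hodge bundle of the normalization.)

The inclusions $\cN(x)\subset\cN(D)$ define a map from $W'=\bigoplus_{x\in D}\omega_x^{-1}$ to $\pi_*(\cN(D)/\cN)$. It is regular on $B$ and an isomorphism over $B^\circ$. Adjoin variables in the elementary bundle $\pi_*\cN\oplus W'$ to $S$, and take the zero locus of the linear map to $R^1\pi_*\cN$. The result is isomorphic to $S\times_B\pi_*\cL$ and has size at most $C^m\sigma(S)$. On its closure the tautological vector gives a section of $\pi_*\cL\otimes\cO(1)$. Hence the values $y[x]$ have order at most $e+1$, and Lemma \ref{bezout}(b) applies.
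\end{proof}

\section{Growth of Gromov-Witten invariants}\label{gw}

Let $Y$ be as in Theorem \ref{growth}(a), with coarse space embedded in $\PP^N$, $N\ge1$. Let $r$ be a common multiple of the orders of its stabilizers. Choose a finite surjection $\tilde Y\to Y$ from a projective scheme \cite{Vis} and, on $\tilde Y$, a surjection
\begin{equation}\label{tangent}
\cO(-a)^{\oplus b}\to T_Y,\qquad a\ge1 .
\end{equation}
The integer $J$ is fixed in Section \ref{charts} in terms of $Y$ alone.

Let $\cK=\cK_{0,n}(Y,\beta)$ be the stack of twisted stable maps \cite{AGV}. Let $\fC$ be its intrinsic normal cone relative to the stack of twisted curves. It lies in the bundle stack $\fE=h^1/h^0(R\pi_*f^*T_Y)$, and $[\cK]^{\rm vir}=0^![\fC]$ \cite{BF}. The various conventions for orbifold invariants differ by factors of at most $r^n$, which do not matter here.

\subsection{Maps with stable domain}

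Choose general coordinates $w_0,\dots,w_N$ on $\PP^N$, and consider the $p=\binom{N+2}2$ hyperplanes $w_i=0$ and $w_i=w_j$. The maps that meet them transversally, in $p|\beta|$ distinct non-special points, form an open substack of $\cK$. By Bertini's theorem it contains the generic point of the support of every component of $\fC$. Marking these points gives a finite \'etale cover of this substack,
\[
\cK^\circ\subset\cK_{0,m}(Y,\beta),\qquad m=n+p|\beta|,
\]
of degree $(|\beta|!)^p$. Call a map {\em slow} if its marked domain is stable and it has degree at most $N(s-2)$ on each component with $s$ special points. This is an open condition.

\begin{lemma}\label{slow}
Every map in the closure of $\cK^\circ$ is slow.
\end{lemma}

\begin{proof}
On a component of a limit map, each of the $p$ linear forms either vanishes identically or vanishes only at special points. Indeed any other isolated zero would deform to an unmarked zero. Suppose that $w_0$, say, is not identically zero on the component. If $w_j/w_0$ has degree $e>0$ there, then the preimage of $\{0,1,\infty\}$ consists of special points. By the Riemann-Hurwitz formula it has at least $e+2$ elements. So $e\le s-2$. It follows that a component of positive degree has $s\ge3$ and degree at most $N(s-2)$. Components of degree zero have $s\ge3$ by stability of the map.
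\end{proof}

Let $\cK^r$ be the stack of maps of class $\beta$, not necessarily representable, from curves in $\Mr$ to $Y$, with trivial monodromy at the last $m-n$ markings. Passing to the relative coarse curve maps $\cK^r$ to the locus in $\cK_{0,m}(Y,\beta)$ with stable domain and those markings untwisted. Raising the order of a node to $r$ amounts to extracting a root of its smoothing parameter \cite{Ols}. So this map is the base change of a root stack over the stack of twisted curves. In particular it is flat and proper of degree one. The locus of stable curves in that root stack is \'etale over $\Mr$.

Choose the test points so that $\mathcal U$ contains the domains of all points of $\cK^\circ$ above the generic points of the supports just mentioned. Put $\cK_B=\cK^r\times_{\Mr}B$, and let $\cK_B^\circ$ be its part over $\cK^\circ$ and $B^\circ$. By Lemma \ref{slow}, the closure $\ovl{\cK_B^\circ}$ in $\cK_B$ is proper and consists of slow maps. Let $g:\cK_B\to\cK$ be the forgetful map. The complex $R\pi_*f^*T_Y$ is compatible with pull-back by $g$.

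\begin{lemma}[Comparison of cones]\label{compare}
Let $\fC_B$ be the relative intrinsic normal cone of $\cK_B$ over $B^\circ$. Write the cycle of its restriction to $\cK_B^\circ$ as $\sum a_\fD[\fD]$, with $\fD$ integral. Then $a_\fD$ is also the multiplicity of the component of $\fC_B$ containing $\fD$, and
\[
\sum a_\fD\,g_*[\ovl\fD]=(|\beta|!)^p\Delta\,[\fC].
\]
\end{lemma}

\begin{proof}
Let $\cK'\to\cK$ be the analogous root construction for $n$ markings. The map $\cK_B\to\cK'$ is defined and smooth near $\cK_B^\circ$, and its restriction to $\cK_B^\circ$ is \'etale. Relative intrinsic normal cones commute with flat base change. So near $\cK_B^\circ$, both $\fC_B$ and its restriction are pulled back by smooth maps from the cone of $\cK'$. This gives the first claim. Over an open set containing the generic points of all the supports, $\cK_B^\circ\to\cK$ is flat, proper and quasi-finite of degree $(|\beta|!)^p\Delta$. This gives the second.
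\end{proof}

\begin{lemma}[Vanishing for slow maps]\label{vanish}
Let $\cE$ be a vector bundle on $Y$. There is a constant $k_0$ such that for all $k\ge k_0$ and all slow maps $f$ in $\cK_B$:
\begin{enumerate}
\item $f^*\cE\otimes\cN\otimes\omega^k$ has no $H^1$, and its push-forward to the coarse curve is globally generated;
\item if $k\le J$ and $Q=D_1+\dots+D_k$, then the map
\[
\bigoplus_{x\in Q}\cE_{f(x)}\otimes\omega_x^{-1}\to H^1(f^*\cE),
\]
which sends simple polar parts at the test points to their coboundaries, is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\tilde Y$ embed $\cE^\vee$ as a subbundle of a sum of copies of some $\cO(c)$, $c\ge0$. A finite cover of any component of the domain lifts to $\tilde Y$. Hence every line subbundle of $f^*\cE^\vee$ on that component has degree at most $cN(s-2)$. The dualizing sheaf is contained in $\omega$, so Serre duality gives the vanishing for $k>cN+1$. Global generation then follows for $k>cN+2$ by Castelnuovo-Mumford regularity.

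A functional annihilating the image in (b) is a section of $f^*\cE^\vee\otimes\omega$ that vanishes at all points of $Q$. By Lemma \ref{test}(c) it vanishes identically on each component once $k\ge cN+2$.
\end{proof}

Part (b) holds even where test points coincide. We will use it on all of $\ovl{\cK_B^\circ}$.

\subsection{Affine charts}\label{charts}

Choose a non-zero vector bundle $\cE$ on $Y$ on whose fibers all stabilizers act faithfully. After twisting by $\cO(-c)$, we may suppose that a positive power of $\det\cE^\vee$ is pulled back from a very ample bundle on the coarse space. Let $\Gamma=\C^\times\times\mu_r^2$. Let $\mathsf R$ be the sum of $\rank\cE+1$ copies of the regular representation of $\mu_r^2$, with $\C^\times$ acting by scalars. Define $\pr:Z\to Y$ to be the open subset of the total space of $\cE\otimes\mathsf R$ consisting of the surjections $\mathsf R^\vee\to\cE$.

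\begin{lemma}\label{quasiaffine}
$Z$ is a smooth quasi-affine variety. It has a locally closed embedding in an affine space by $\Gamma$-eigenfunctions of positive $\C^\times$-weight.
\end{lemma}

\begin{proof}
By faithfulness, $Z$ and the frame bundle of $\cE$ are algebraic spaces. The frame bundle is affine over $Y$, hence affine over the coarse space by Serre's criterion. Let $\mu$ be a maximal minor with respect to an eigenbasis of $\mathsf R$. The locus $\mu\ne0$ is the product of the frame bundle and an affine space. For a suitable $j>0$, the functions $\varsigma\mu^j$ with $\varsigma\in H^0(\det\cE^{-j})$ therefore have affine non-vanishing loci, and these loci cover $Z$. They are eigenfunctions of positive weight. Take finitely many of them that cover $Z$, together with eigenfunctions generating each of the coordinate rings, multiplied by a high power of the corresponding $\varsigma\mu^j$.
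\end{proof}

Let $F=(F_j)$ be eigenfunctions generating the ideal of the closure of $Z$. Fix $k\ge2$ such that Lemma \ref{vanish} holds for $\cE$, $T_Y$ and $\cO(-a)$. Fix $J>k(e+1)$, where $e$ is the largest weight of a coordinate or of an $F_j$. Put
\[
Q=D_1+\dots+D_k,\qquad\eta=\eta_1\cdots\eta_k .
\]

A pair of torsion bundles $\cN_1,\cN_2$ defines, together with $\omega^k$, a $\Gamma$-torsor on $\cC$. It twists the affine space into a bundle $\cL$, and it twists the target of $F$ into a bundle $\cL'$. Both are sums of boundedly many line bundles of the form $\cN\otimes\omega^{ki}$ with $1\le i\le e$. A {\em lift} of $f$ is a section $y$ of $\cL$ that takes values in the twisted form of $Z$ and induces $f$. Equivalently, it is a surjection $\mathcal R^\vee\to f^*\cE$, where $\mathcal R$ is the twisted form of $\mathsf R$. By Lemma \ref{vanish}(a), the lifts form an open subset of a vector bundle over the slow locus of $\cK_B$.

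\begin{lemma}[Existence of lifts]\label{lifts}
Every slow map has a lift for at least one of the at most $r^{2m}$ pairs $\cN_1,\cN_2$.
\end{lemma}

\begin{proof}
Refine the dual tree to a trivalent tree. Color its vertices properly with two colors, and its edges and legs properly with three. At a vertex of the first color assign the outgoing values $(1,0)$, $(0,1)$, $(-1,-1)\in(\Z/r)^2$ according to the edge colors. At the other vertices assign their negatives. This is a flow. Its values on the legs define $\cN_1,\cN_2$, and its value on an edge gives their characters at the corresponding node, up to sign.

At every special point these two characters generate the character group. So each character of the stabilizer occurs in the fiber of $\mathcal R$ more than $\rank\cE$ times. Hence, at every point of the curve, the non-surjective equivariant maps from the fiber of $\mathcal R^\vee$ to that of $f^*\cE$ have codimension at least two. By the global generation in Lemma \ref{vanish}(a), a general homomorphism $\mathcal R^\vee\to f^*\cE$ is surjective.
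\end{proof}

\subsection{The obstruction cone}

Let $\cK^+=\ovl{\cK_B^\circ}\times_{Y^\Pi}\tilde Y^\Pi$. It is proper. Let $h_x$ be the pull-back of $\cO(1)$ by evaluation at $x$, and give $\cK^+$ the list $(\omega_x,h_x)_{x\in\Pi}$. By \eqref{tangent} and Lemma \ref{vanish}(b), taking coboundaries of polar parts defines a smooth surjection
\begin{equation}\label{W}
W=\bigoplus_{x\in Q}(h_x^{-a}\otimes\omega_x^{-1})^{\oplus b}\longrightarrow g^*\fE
\end{equation}
from an elementary bundle. Here $g$ also denotes the map $\cK^+\to\cK$.

\begin{proposition}[Size of the obstruction cone]\label{cone}
There are integral cones $\fD_\nu\subset g^*\fE$ over $\cK^+$, with preimages $\cD_\nu\subset W$, and positive rational numbers $a_\nu$, such that
\[
[\fC]=\sum_\nu a_\nu\,g_*[\fD_\nu],\qquad\sum_\nu a_\nu\,\sigma(\cD_\nu)\le C^mn! .
\]
\end{proposition}

\begin{proof}
For each $\fD$ in Lemma \ref{compare}, choose a component of its preimage over $\cK^+$ that dominates it, and let $\fD_\nu$ be the closure. Its degree over $\ovl\fD$ is at least one, because $\tilde Y\to Y$ is representable. So the first equation holds with $a_\nu\le a_\fD/((|\beta|!)^p\Delta)$. Since $m!\le(p+1)^mn!\,(|\beta|!)^p$, it remains to prove that
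\begin{equation}\label{goal}
\sum a_\fD\,\sigma(\cD_\nu)\le C^mm!\,\Delta .
\end{equation}
By Lemma \ref{lifts} we may fix the pair $\cN_1,\cN_2$ and sum only over those $\fD$ whose general map has a lift. Until the end of the proof we use the list $(\omega_x)$.

{\em Step 1: The cone in the chart.} Let $\mathcal V=\mathcal T\times_B\pi_*\cL$. It is smooth over $B^\circ$, and it has size at most $C^mm!\Delta$ by \eqref{sizeT} and Proposition \ref{adjoin}. Let $\cZ\subset\mathcal V$ be the stack of lifts of slow maps in $\cK_B$. The values at $\Pi$ embed $\pi_*\cL'$ as a subbundle of a trivial bundle. So $\cZ$ is open in the zero scheme of the polynomials $F(y[x])$, $x\in\Pi$. By Lemma \ref{bezout}(c), the cycle of its normal cone satisfies
\[
\sigma([\Cone(\cZ)])\le C^mm!\,\Delta .
\]

The differential $dF$ embeds the normal bundle $y^*N_Z$ in $\cL'$. A point of the cone over $y$ is a section $v\in H^0(y^*N_Z)$, and its coordinates are the values $v[x]$. Since $H^1(\cL)=0$, the complex $\pi_*\cL\to\pi_*y^*N_Z$ represents $R\pi_*y^*T_Z$, which gives the obstruction theory of $\cZ$ over $\mathcal T$. The map $\cZ\to\cK_B$ is smooth. By functoriality of the intrinsic normal cone, $\Cone(\cZ)$ is therefore smooth over $\fC_B$. It is the preimage of $\fC_B$ under the map given on fibers by
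\begin{equation}\label{delta}
H^0(y^*N_Z)\to H^1(y^*T_Z)\to H^1(f^*T_Y).
\end{equation}

{\em Step 2: The incidence conditions.} Let $A_\fD\subset\Cone(\cZ)$ be the preimage of $\fD$. The locus $\cK_B^\circ$ is open in the locus where each $f(z_i)$, $i>n$, lies on its hyperplane. These conditions are polynomial equations of bounded degree in $y[z_i]$, because hyperplanes vary in one algebraic family. The components of the $A_\fD$ are thus among the components of the zero loci of these equations on the components of $\Cone(\cZ)$. The multiplicities match by Lemma \ref{compare}. Hence
\begin{equation}\label{step2}
\sum a_\fD\,\sigma(A_\fD)\le C^mm!\,\Delta .
\end{equation}

{\em Step 3: Polar parts.} Adjoin to $A_\fD$ a section $u$ of $\cL\otimes\omega^k$ and vectors $\theta_x\in\omega_x^{-1}$ for $x\in Q$. Impose the equations
\[
dF_{y[x]}(u[x])=\eta[x]\,v[x]\quad(x\in\Pi),\qquad d\eta(\theta_x)\,t_x^k=1\quad(x\in Q).
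\]
Here $d\eta$, the derivative of $\eta$ at its zero $x$, is a regular section of $\omega_x^{k+1}$ on $B$ and is non-zero on $B^\circ$. The resulting reduced locus $A'_\fD$ has size at most $C^m\sigma(A_\fD)$.

By the choice of $J$, the first equations say that $dF_y(u/\eta)=v$. Thus $u/\eta$ is a meromorphic lift of $v$ to $\cL$ with simple poles along $Q$. By the second equations its polar part at $x\in Q$ is $u[x]\otimes\theta_x$, and $u[x]$ is tangent to $Z$ at $y[x]$. The coboundary of these polar parts is, up to sign, the image of $v$ in $H^1(y^*T_Z)$.

Conversely, since $H^1(\cL)=0$, any collection of polar parts tangent to $Z$ is realized by some $u/\eta$. Then $v=dF_y(u/\eta)$ is a regular section of $y^*N_Z$. We conclude from \eqref{delta} that, for a fixed lift $y$, the tuples
\[
\big(d\pr(u[x])\otimes\theta_x\big)_{x\in Q}\in\bigoplus_{x\in Q}T_{f(x)}Y\otimes\omega_x^{-1}
\]
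arising from $A'_\fD$ are exactly those whose coboundary lies in $\fD$.

{\em Step 4: Passage to $W$.} Let $\Theta$ parametrize the following data: a tangent vector $\zeta$ to $Z$, a lift to $\tilde Y$ of the underlying point of $Y$, a vector $\epsilon\in\cO(-a)^{\oplus b}$ at that lift mapping to $d\pr(\zeta)$, and a vector $\epsilon'\in\cO(-1)$ there. This is a fixed scheme, affine and surjective over the tangent bundle of $Z$. So it is quasi-affine. View $\cO(-a)$ and $\cO(-1)$ as subbundles of trivial bundles. Embed $\Theta$ in an affine space by coordinates that include those of the tangent bundle of $Z$ and the components of $\epsilon$ and $\epsilon'$.

For each $x\in\Pi$ adjoin to $A'_\fD$ a point of $\Theta$, lying over $(y[x],u[x])$ if $x\in Q$ and over $(y[x],0)$ otherwise. This takes $O(m)$ new variables and equations of bounded degree. So the resulting reduced locus $A''_\fD$ has size at most $C^m\sigma(A_\fD)$. The map
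\[
A''_\fD\to W\oplus\bigoplus_{x\in\Pi}h_x^{-1},\qquad\text{with components }(\epsilon_x\otimes\theta_x)_{x\in Q}\text{ and }(\epsilon'_x)_{x\in\Pi},
\]
has order at most two. By Step 3 its image consists of all points over $\fD$ whose map has a lift. So some component of $A''_\fD$ dominates $\cD_\nu\times\bigoplus h_x^{-1}$. By Lemma \ref{bezout}(b) and (a), the size of $\cD_\nu$ for the list $(\omega_x,h_x)$ is at most $C^m\sigma(A_\fD)$. Together with \eqref{step2} this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}(a)]
By Proposition \ref{cone} and \cite[Example 4.1.8]{Ful}, $[\cK]^{\rm vir}$ is the part of the expected dimension of
\[
\sum_\nu a_\nu\,g_*\big(c(W)\cap s(\cD_\nu)\big).
\]
Since $W$ is elementary, $c(W)$ is a polynomial in the members of the list, and the absolute values of its coefficients have sum at most $C^m$. Apply Lemma \ref{forms}, for the rigidified inertia stack, to the product of each monomial with each component of $s(\cD_\nu)$. The classes $\ev_i^*\cO(1)$ belong to the list. So the invariant is at most $C^m\prod\|\gamma_i\|\sum_\nu a_\nu\sigma(\cD_\nu)$ in absolute value.
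\end{proof}

\subsection{Equivariant invariants}

The hyperplanes and test points are not invariant under a torus. We therefore compare the equivariant virtual class with Proposition \ref{cone} birationally.

\begin{lemma}\label{generated}
Let $\pi:\cC\to S$ be a family of prestable curves of genus zero over a projective variety. Let $L'$ be a globally generated line bundle on $\cC$ of positive relative degree. Then $(R^1\pi_*(L')^{-1})^\vee=\pi_*(\omega_\pi\otimes L')$ becomes globally generated after an alteration of $S$.
\end{lemma}

\begin{proof}
Given a point of $S$, choose a section $\varsigma$ of $L'$ whose zeros on that fiber are simple and non-singular. After an alteration the zeros on the general fiber extend to disjoint smooth sections $x_1,\dots,x_e$ of a prestable model dominating $\cC$. Passing to this model does not change the bundle in question. Multiply $\varsigma$ by the relative one-forms with simple poles at $x_1$ and $x_j$ and residues $1$ and $-1$. The products are global sections, and they span the fibers above a neighborhood of the given point. Finitely many such neighborhoods cover $S$.
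\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}(b)]
We may assume that the $\gamma_i$ belong to the basis $e_a$, and that $\beta\ne0$. Take $Y=\tilde Y=X$, equivariantly embedded. Twist the summands of the source of \eqref{tangent} by characters and choose that map to be equivariant. Then $W^0=R^1\pi_*f^*\cO(-a)^{\oplus b}$ is an equivariant bundle of rank $O(m)$ on $\cK$. The map \eqref{W} factors through $W\to g^*W^0$, which is surjective by Lemma \ref{vanish}(b). So $\cD_\nu$ is the preimage of a cone $\cD_\nu^0\subset g^*W^0$. The cycle $\sum a_\nu g_*[\cD^0_\nu]$ is the preimage of $[\fC]$ in $W^0$. It is $T$-invariant and defines the equivariant virtual class.

The invariant is a polynomial in $\lambda$ of degree $O(m)$, so it suffices to bound each coefficient. The coefficient of $\lambda^\mu$ is an integral over the associated bundle $\cK_P\to P=\prod_j\PP^{\mu_j}$. Let $H_j$ be the hyperplane bundles and $H=\bigotimes H_j$. We add the $H_j$ to the list, so that $\sigma(\cD_\nu\times P)=\sigma(\cD_\nu)$.

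Trivialize the $T$-torsor over the open cell of $P$. The product of $P$ with the support of $\cD_\nu$ then maps rationally to $\cK_P$. Replace this product by an alteration $S$ on which that map is regular, and on which the two families of stable maps have a common prestable domain. We take strict transforms of all cones. This multiplies sizes and integrals by the degree of the alteration, which cancels in the end. Let $\cD_P\subset W^0_P$ be the closure, over $S$, of the cone given by $\cD^0_\nu$ on the open cell. The virtual class of $\cK_P$ is the sum over $\nu$ of the push-forwards of $0^![\cD_P]$, with weights $a_\nu$ divided by these degrees.

For a bounded $c$, the bundle $L'=\cO(1)_P\otimes H^c$ on $X_P$ is generated by products of weight vectors in $H^0(X,\cO(1))$ with sections from $P$. In our trivialization these products have poles of bounded order along the complement of the cell. After increasing $c$, we obtain on the common domain a regular map $L'\to\cO(1)\otimes H^{2c}$, which is an isomorphism over the cell. Put $h_i'=\ev_i^*L'$ and $W'=W^0_P\otimes H^{-c'}$. For suitable bounded $c',c''$ we get:
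\begin{itemize}
\item regular maps $h_{z_i}^{-1}\otimes H^{-2c}\to(h'_i)^{-1}$ and $\varphi:W\otimes H^{-c''}\to W'$, which over the cell are the given isomorphisms and the given surjection;
\item after a further alteration, an exact sequence $0\to K\to\cO^M\to(W')^\vee\to0$. This follows from Lemma \ref{generated}, and we can take $M=\rank W'+\dim S=O(m)$ general sections.
\end{itemize}
In particular $W'$ and $K$ are seminegative.

Let $\cD'=\cD_P\otimes H^{-c'}\subset W'$. It is the closure of the image of $\cD_\nu\times H^{-c''}$ under a map of order two. Over the cell, $K$ is the kernel of $\cO^M\to W^\vee\otimes H^{c''}$. We can write this condition with values in a trivial bundle: adjoin a vector in $W\otimes H^{-c''}$ with all components non-zero, and multiply componentwise. Lemma \ref{bezout} now gives, for the list enlarged by the $h_i'$,
\[
\sigma(\cD'\times_SK)\le C^m\sigma(\cD_\nu).
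\]
We have $c((W')^\vee)=c(K)^{-1}$. So each class $c_i((W')^\vee)\cap s_j(\cD')$ is a push-forward of a product of nef classes, and the sum of these classes is $s(\cD'\times_SK)$. Undoing the twist by $H^{-c'}$ expands Chern and Segre classes binomially. Hence $0^![\cD_P]$ is a combination of these classes times monomials in the $H_j$, and the absolute values of the coefficients have sum at most $C^m$.

It remains to make Lemma \ref{forms} uniform in $P$. Use the Cartan model and the Hopf connection. Each $e_a$ is represented on $X_P$ by a bounded sum of products of Fubini-Study forms from $P$ with fixed vertical forms. For $c$ large, $c_1(L')$ is represented by a vertical K\"ahler form plus a semipositive horizontal form. The pointwise inequality in Lemma \ref{forms} applies to the vertical forms. It is preserved by multiplication with semipositive $(1,1)$-forms, since at a point this amounts to summing restrictions to complex subspaces. So the lemma holds on $X_P$, with a constant independent of $P$, if the integrand on the right is $\prod(1-h'_i)^{-1}\prod(1-H_j)^{-1}$. The coefficient is therefore at most $C^m\sum a_\nu\sigma(\cD_\nu)\le C^mn!$ in absolute value.
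\end{proof}

\section{The localized gauged potential}\label{gauged}

We return to $Y=X\qu G$. Replacing $L$ by a power only rescales the energy. So we may assume that $L$ is very ample and descends to a very ample bundle on the coarse space of $Y$. The number of effective classes of degree at most $j$, in $X$ or in $Y$, is bounded by a polynomial in $j$. By Theorem \ref{growth}, the quantum product of $Y$ and the $T$-equivariant quantum product of $X$ converge for small bulk and Novikov parameters. The product on $H_G(X)$ is the restriction of the one on $H_T(X)$.

\subsection{Fundamental solutions}

For $X$ with its $T$-action, or for $Y$, define the operator $M(\tau,\hbar)=\sum q^\beta M_\beta$ by
\[
(Ma,b)=(a,b)+\sum_{n,\beta}\frac{q^\beta}{n!}\Big\langle a,\tau,\dots,\tau,\frac b{\hbar-\psi}\Big\rangle_{0,n+2,\beta}.
\]
We write $M_X,M_Y$ for the two cases, and put $J_X=M_X1$ and $J_Y=M_Y1$. Both have the form $1+\tau/\hbar+O(\hbar^{-2})$. Let $h$ be the class of $L$, and let $\partial_Eq^\beta=E(\beta)q^\beta$. The following equations are standard \cite{Giv,I2}:
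\begin{equation}\label{qde}
\hbar\,\partial_aM=M\circ(a\,\star_\tau),\qquad\hbar\,\partial_EM=M\circ(h\,\star_\tau)-h\circ M,\qquad M(\hbar)^{-1}=M(-\hbar)^*.
\end{equation}
For $X$ we write $\tau=\sum\tau_ae_a$ and give $\tau_a$ and $\lambda$ numerical values, with all $|\lambda_j|\le1$. The eigenvalues of $\ad h$ are then the numbers $\chi(\lambda)$, where $\chi$ is a difference of two weights of $L$ at fixed points. For $Y$ the only such $\chi$ is zero.

We will use twice the following estimate. If $0<|\hbar|\le1$, and $S$ is a subset of a coset of $\Z$ in $\C$ with $|w|\ge\delta>0$ for all $w\in S$, then
\begin{equation}\label{stirling}
\prod_{w\in S}\max\big(1,|\hbar w|^{-1}\big)\le C_\delta^{1/|\hbar|}.
\end{equation}
Indeed, for each integer $i\ge0$ at most two elements of $S$ satisfy $i\le|\operatorname{Re}w|<i+1$, and $\prod_{i\ge1}\max(1,t/i)\le e^t$ for $t>0$.

\begin{lemma}[Growth of the fundamental solution]\label{fund}
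Let $\tau$ lie in a sufficiently small ball. Then $M_\beta$ is meromorphic in $(\lambda,\hbar)$ for $\hbar\ne0$, with poles only where $j\hbar+\chi(\lambda)=0$ for an integer $j\ge1$. For each $\delta>0$ there is a constant $C$ such that
\[
\|M_\beta\|\le C^{E(\beta)+1/|\hbar|}
\]
whenever $0<|\hbar|\le1$ and $|j+\chi(\lambda)/\hbar|\ge\delta$ for all $j\ge1$ and all $\chi$.
\end{lemma}

\begin{proof}
Integrating the first equation of \eqref{qde} along a ray, at $q=0$, gives $\|M_0\|\le C^{1/|\hbar|}$. By the divisor equation $h\,\star_\tau=h+\sum_{\beta\ne0}q^\beta A_\beta$. By Theorem \ref{growth}, $\sum_{E(\beta)=j}\|A_\beta\|\le C^j$. The second equation of \eqref{qde} reads
\[
\big(E(\beta)\hbar+\ad h\big)M_\beta=\sum_{\beta'\ne\beta}M_{\beta'}A_{\beta-\beta'}.
\]
This gives the claim about poles. The operator $\ad h$ is bounded and acts on a space of fixed dimension. Cramer's rule therefore bounds the norm of $(j\hbar+\ad h)^{-1}$ by $C\prod_\chi\max(1,|j\hbar+\chi(\lambda)|^{-1})$, with eigenvalues counted with multiplicity. Iterate the recursion. The result is a sum over at most $2^{E(\beta)}$ strictly increasing sequences of energies $j$, and \eqref{stirling} bounds the product of the resolvents along each sequence.
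\end{proof}

\subsection{Circle-fixed gauged maps}

Let $\hat\kappa(\alpha,\hbar)$ be the extension of $\kappa_X^G$ that is equivariant for rotation of the affine line. Its coefficients in $q$ and $\alpha$ are polynomials in $\hbar$, and $\hat\kappa|_{\hbar=0}=\kappa_X^G$.

Consider the representable gauged maps from weighted projective lines $\PP[1,r']$ to $X$, with $n$ markings and with stable sphere bubbles in the fibers, whose value at $\infty$ is semistable. Let $\mathcal F_{n,d}$ be the locus of those of class $d$ that are fixed by rotation and have all markings and bubbles over $0$. The {\em localized gauged potential}, denoted $\tau^G_{X,\pm}$ in \cite{W1}, is
\[
I(\alpha,\hbar)=\sum_dq^dI_d=\sum_{n,d}\frac{q^d}{n!}\,\ev_{\infty,*}\frac{\ev^*(\alpha,\dots,\alpha)\cap[\mathcal F_{n,d}]^{\rm vir}}{e(N^{\rm vir})}.
\]
We take $\hbar$ to be the tangent weight at $0$. The push-forward includes the usual involution of $I_Y$ and a constant factor on each sector; neither affects our estimates. We use the following result of Woodward, see \cite[Theorem 1.6]{W1} and \cite[Section 9]{W3}. The morphism that occurs in it is the equivariant one, as in the corrected arXiv version of \cite{W1}.

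\begin{theorem}[Woodward's localized adiabatic limit theorem]\label{adiabatic}
As formal series in $q$ and $\alpha$,
\[
J_Y(\hat\kappa(\alpha,\hbar),\hbar)=I(\alpha,\hbar).
\]
\end{theorem}

We now express $I$ through $J_X$. The description of the fixed loci is Woodward's clutching construction \cite[Section 9]{W3}. The torus localization is the usual computation of shift operators \cite{BMO,I3}. Sums of the same kind occur in the reduction conjecture of Iritani and Sanda \cite{I4}, and Gonz\'alez \cite{Gon} relates $\hat\kappa$ to shift operators directly.

Let $\phi$ be a dominant rational cocharacter of $T$, and let $g=\exp(2\pi i\phi)$, with centralizer $G_g$. Let $P_\phi\subset G_g$ be the subgroup of elements $\gamma$ for which $z^\phi\gamma z^{-\phi}$ is regular at $z=0$. It is a parabolic subgroup of the identity component, so $G_g/P_\phi$ is projective. Push-forward followed by restriction to the semistable locus gives a map
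\[
\Psi_\phi:H_{P_\phi}(X^g)\to H_{G_g}(X^g)\to H(I_Y).
\]
For a component $F$ of $X^T$, let $d(F,\phi)\in H_2^G(X,\Q)$ be the image of $\phi\in H_2^T(\mathrm{pt},\Q)$ under the inclusion of a point of $F$. For a $T$-bundle $V$ on $F$ put
\[
\Hyp_\phi(V)=\prod_\varrho\frac{\prod_{c\le0}(\varrho+c\hbar)}{\prod_{c\le\chi(\phi)}(\varrho+c\hbar)}.
\]
Here $\varrho$ runs over the equivariant Chern roots, $\chi$ is the weight of $\varrho$, and $c\in\chi(\phi)+\Z$. Let $R_\phi$ be $\Hyp_\phi(\mathfrak g)^{-1}$ with the factors for $c=0$ omitted.

\begin{proposition}[Clutching formula]\label{clutch}
We have $I=\sum_\phi\Psi_\phi(R_\phi J_\phi)$. The coefficients of $J_\phi$ in $q$ and $\alpha$ lie in $H_{P_\phi}(X^g)((\hbar^{-1}))$. Their restrictions to $X^T$ are rational functions, regular at $\lambda=0$ for $\hbar\ne0$, and
\begin{equation}\label{Jphi}
J_\phi|_F=q^{d(F,\phi)}\,\Hyp_\phi(N_F)\,\Big(J_X(\alpha,\hbar)|_F\Big)\Big|_{\lambda\mapsto\lambda+\phi\hbar}.
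\end{equation}
There are an integer $r$ and a constant $C$ such that, if $\phi$ contributes to $I_d$, then $r\phi$ is integral and $\|\phi\|+\|d\|\le CE(d)$.
\end{proposition}

\begin{proof}
The bundle of a fixed gauged map is equivariant for a finite cover of the rotation group. Over $\mathbb A$ it can therefore be trivialized so that rotation acts through a dominant rational cocharacter $\phi$. The section is then $z\mapsto z^\phi x$ with $x\in X^g$ semistable, and the order of the stacky point is the order of $g$. The isomorphisms between such maps are given by $P_\phi$. Let $\cM_\phi$ be the proper stack of rotation-fixed stable sections of the associated $X$-bundle with markings and bubbles only over $0$. Evaluation at $\infty$ maps it to $X^g$. The $\phi$-part of $\mathcal F_{n,d}$ is the quotient by $P_\phi$ of the part of $\cM_\phi$, with $n$ markings and class $d$, that lies over the semistable locus.

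A line bundle of degree $\chi(\phi)$ and rotation weight zero at $\infty$ has weights $c\hbar$, with $c\in\chi(\phi)+\Z$, on its cohomology. The range is $0\le c\le\chi(\phi)$ for $H^0$ and $\chi(\phi)<c<0$ for $H^1$. So the fixed part of the cohomology of the adjoint bundle is the Lie algebra of $P_\phi$, and the moving part contributes the factor $R_\phi$. Define $J_\phi$ by the same formula as $I$, using $\cM_\phi\to X^g$ and working $P_\phi$-equivariantly. Base change to the semistable locus gives the formula for $I$. Only classes of non-zero rotation weight are inverted, which gives the regularity at $\lambda=0$.

Now apply virtual localization \cite{GP} for $T$ to $\cM_\phi$. A $T$-fixed point is a constant section through a point of some $F$, with a $T$-fixed stable map attached over $0$. By the weights just listed, the constant section contributes $q^{d(F,\phi)}\Hyp_\phi(N_F)$ to the restriction to $F$. This includes the Euler class of the normal bundle of $F$ in $X^g$. Moving the point of attachment and smoothing the node contribute $1/(\hbar(\hbar-\psi))$, and a single marking at $0$ contributes $\alpha/\hbar$. So the attached data sum to $J_X|_F$. The equivariant parameter on the fiber over $0$ is $\lambda+\phi\hbar$, which proves \eqref{Jphi}.

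If $\phi$ contributes to $I_d$, then $g$ fixes a stable point, so its order is bounded. The energy of the section $z^\phi x$ is the Hilbert-Mumford weight $-\min\chi(\phi)$, where $\chi$ runs over the weights of the non-zero coordinates of $x$. By stability the convex hull of these weights contains $0$ in its interior, and there are finitely many such hulls. Bubbles have non-negative energy, so $\|\phi\|\le CE(d)$. Finally, a non-empty proper part of $\cM_\phi$ contains a $T$-fixed point. So $d=d(F,\phi)+\beta$ with $\beta$ effective. Then $E(\beta)\le CE(d)$, and hence $\|d\|\le CE(d)$.
\end{proof}

\begin{proposition}[Growth of the gauged potential]\label{Ibound}
There are constants $\delta,m_0,C$ with the following property. Put $m_d=m_0(1+E(d))$. Then the series $I_d(\alpha,\hbar)$ converges uniformly for $\|\alpha\|\le\delta$ and $|\hbar|=1/m_d$, and there $\|I_d\|\le C^{m_d}$.
\end{proposition}

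\begin{proof}
The number of contributing $\phi$ is polynomial in $m_d$, so fix one of them. There are only finitely many maps $\Psi_\phi$, because $g$ has bounded order and $P_\phi$ is determined by $g$ and the signs of the roots on $\phi$. Each of them vanishes above a fixed degree. Restriction from $H_{P_\phi}(X^g)$ to $H_T(X^T)$ is injective. It therefore suffices to bound the Taylor coefficients at $\lambda=0$, up to a fixed order, of the coefficient of $q^d$ in $R_\phi J_\phi|_F$.

Substitute $\lambda=\hbar\mu$. This changes those Taylor coefficients by bounded powers of $m_d$. Consider the finite set of non-zero characters $\chi$ that are roots, weights of some $N_F$, or differences of weights of $L$. Choose a polydisc in $\mu$ on which $|\chi(\mu)|\le1/(2r)$ for all these $\chi$, and on whose distinguished boundary none of them vanishes. Rapidly decreasing radii will do.

By \eqref{Jphi} and Lemma \ref{fund}, each Taylor coefficient in $\alpha$ has poles only on hyperplanes $\chi(\mu)\in\frac1r\Z$. Those that meet the polydisc pass through the origin, where the function is regular. So there are no poles in the polydisc. By Cauchy's formula it is enough to bound the function on the distinguished boundary. There, all numbers $\chi(\mu)+c$ with $c\in\frac1r\Z$ are bounded away from zero.

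The products $R_\phi$ and $\Hyp_\phi(N_F)$ have $O(m_d)$ factors. Each factor is the Euler class of a fixed bundle with a bounded weight $w=\hbar(\chi(\mu)+c)$, or the inverse of such a class. Its norm is at most $C\max(1,|w|^{-1})^{C}$. By \eqref{stirling} both products are at most $C^{m_d}$.

Choose $m_0\ge1$ so large that $\lambda+\phi\hbar=\hbar(\mu+\phi)$ lies in the unit polydisc. The coordinates of $\alpha$ in the basis $e_a$, evaluated at this point, then have norm at most $\|\alpha\|$. The classes $\beta$ with $d=d(F,\phi)+\beta$ have energy $O(m_d)$. Lemma \ref{fund} bounds the last factor of \eqref{Jphi} by $C^{m_d}$ for $\alpha$ in a fixed ball, on which that factor is holomorphic in $\alpha$. Shrinking the ball gives uniform convergence.
\end{proof}

\subsection{Convergence of the quantum Kirwan morphism}

By Proposition \ref{clutch}, the classes that occur in $I$, $M_X$ and $M_Y$ lie in a monoid
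\[
\Sigma=\{d\in\text{a fixed lattice}:\|d\|\le C_0E(d)\}.
\]
The number of its elements of energy at most $j$ is bounded by a polynomial in $j$. Theorem \ref{adiabatic} and induction on the energy and the degree in $\alpha$ show that $\hat\kappa$ is supported on $\Sigma$ as well. Let $\Lambda_\varepsilon$ be the Banach algebra of series $\sum_{d\in\Sigma}c_dq^d$ with finite norm $\sum|c_d|\varepsilon^{E(d)}$.

Define the formal series
\[
\Phi(\tau,\alpha)=\operatorname{Res}_{\hbar=0}\;M_Y(\tau,\hbar)^{-1}I(\alpha,\hbar)\,d\hbar .
\]
This makes sense because every coefficient in $q,\tau,\alpha$ is a Laurent polynomial in $\hbar$. At $q=0$ and $\alpha=0$ we have $I=1$, and so $\Phi=-\tau$.

\begin{lemma}[Residue equation]\label{residue}
The series $\tau=\kappa_X^G(\alpha)$ is the unique formal solution of $\Phi(\tau,\alpha)=0$ with no constant term.
\end{lemma}

\begin{proof}
Uniqueness is the formal implicit function theorem. Write $\hat\kappa=\kappa_X^G+\hbar\nu$, where $\nu$ has no constant term and no negative powers of $\hbar$. By Taylor's formula and Theorem \ref{adiabatic},
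\[
I=\sum_{j\ge0}\frac1{j!}\sum_{a_1,\dots,a_j}\nu_{a_1}\cdots\nu_{a_j}\,\big(\hbar\partial_{a_1}\cdots\hbar\partial_{a_j}J_Y\big)(\kappa_X^G,\hbar).
\]
By \eqref{qde}, each of these derivatives is $M_Y$ applied to a polynomial in $\hbar$. So $M_Y(\kappa_X^G,\hbar)^{-1}I$ has no negative powers of $\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may compute the residue of each term on its own circle:
\[
\Phi(\tau,\alpha)=\sum_{d\in\Sigma}\frac{q^d}{2\pi i}\oint_{|\hbar|=1/m_d}M_Y(\tau,-\hbar)^*I_d(\alpha,\hbar)\,d\hbar .
\]
By Lemma \ref{fund} and Proposition \ref{Ibound}, the term involving $M_{Y,\beta}$ and $I_d$ is at most $C^{1+E(\beta)+E(d)}$ for $\tau$ and $\alpha$ in fixed balls. Cauchy's estimates allow us to substitute any $\tau\in H^{\rm even}(I_Y)\otimes\Lambda_\varepsilon$ of norm less than a fixed $\delta'$. For small $\varepsilon$, the sum then converges to a holomorphic map of $(\tau,\alpha)$ with values in $H^{\rm even}(I_Y)\otimes\Lambda_\varepsilon$.

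The non-zero energies in $\Sigma$ are bounded below, and $\Phi=-\tau$ at $q=0$, $\alpha=0$. So $\tau+\Phi(\tau,\alpha)$ tends to zero, uniformly for $\|\tau\|<\delta'$, as $\varepsilon$ and $\|\alpha\|$ tend to zero. By Cauchy's estimates again, this map is a contraction of the ball $\|\tau\|\le\delta'/2$ when $\varepsilon$ and $\|\alpha\|$ are small. Its iterates starting from $0$ converge uniformly to a fixed point, which is holomorphic in $\alpha$ and has no constant term. By Lemma \ref{residue} the Taylor series of the fixed point is $\kappa_X^G$. Thus there are $\varepsilon,\delta>0$ such that
\begin{equation}\label{local}
\sum_d\varepsilon^{E(d)}\|\kappa_d(\alpha)\|\le\delta'/2\qquad\text{for }\|\alpha\|\le\delta .
\end{equation}
We may take $\varepsilon,\delta,\delta'$ small enough that both quantum products converge. For $e^{-\rho}\le\varepsilon$, the substitution $q^d=e^{-\rho E(d)}$ is a homomorphism $\Lambda_\varepsilon\to\C$ of norm one. The two sides of \eqref{star} are holomorphic in $\alpha$ with coefficients in $\Lambda_\varepsilon$, and they have the same Taylor series. This proves (b).

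For (a), write $\alpha=\gamma+\alpha'$, where $\gamma\in H_G^{\le2}(X)$ and $\alpha'=\sum_{j\ge2}\alpha_j$ with $\alpha_j$ of degree $2j$. By \eqref{Jphi} and the string and divisor equations, adding $\gamma$ to the argument of $I$ multiplies $I$ by $e^{\gamma/\hbar}$ and replaces $q^d$ by $q^de^{(\gamma,d)}$. Adding $\gamma|_Y$ to the argument of $M_Y$ has the same effect. By Lemma \ref{residue},
\[
\kappa_0(\alpha)=\gamma|_Y+\kappa_0(\alpha'),\qquad\kappa_d(\alpha)=e^{(\gamma,d)}\kappa_d(\alpha')\quad(d\ne0).
\]
For $0<s\le1$ put $\alpha'_s=\sum s^{j-1}\alpha_j$, so that $\|\alpha'_s\|\le s\|\alpha\|$. By the virtual dimension formula, the component of $\kappa_d(\alpha'_s)$ of age-shifted degree $2k$ is $s^{k-1+(c_1^G(X),d)}$ times the same component of $\kappa_d(\alpha')$. Given $R\ge\delta$, take $s=\delta/R$. Since $\|d\|\le C_0E(d)$, these identities and \eqref{local} show that $\kappa_d$ is holomorphic and at most $C^{1+E(d)}$ on the ball of radius $R$, with $C$ depending on $R$. The last claim of (a) follows from the polynomial growth of $\Sigma$.
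\end{proof}

\end{document}
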